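\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}

\newcommand\CC{\mathbb{C}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\sJ{\mathsf{J}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\HS{\mathrm{HS}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}

\begin{document}

\title{On the trace class condition and Cardy's formula for conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

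\begin{abstract}
We prove that $e^{-tL_0}$ is trace class for every $t>0$ in the vacuum representation of every conformal net. We show that the vacuum character grows no faster than Cardy's formula predicts, and that the coefficient of the Cardy term is $\mu^{-1/2}$, where $\mu\in[1,\infty]$ is the two-interval index. In particular, the central charge and vacuum character decide whether a net is completely rational. The proof identifies the character with the four-point function that tests rigidity of the twisted sector of the permutation orbifold.
\end{abstract}

\tableofcontents

\section{Introduction}

A conformal net describes a unitary chiral conformal field theory by a diffeomorphism-covariant family of von Neumann algebras $\cA(J)$ attached to intervals $J\subset S^1$. Its axioms require the conformal Hamiltonian $L_0$ to be positive, but they place no explicit bound on the multiplicities of its eigenvalues. The \emph{trace class condition}, that the vacuum character
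\[
\chi_\cA(t)=\Tr e^{-2\pi t(L_0-c/24)}
\]
be finite for all $t>0$, has therefore served as an additional hypothesis. It implies nuclearity and the split property \cite{GF,BDL}. Morinelli, Tanimoto and Weiner showed that the split property follows from the axioms \cite{MTW}. To our knowledge, the same question has remained open for the trace class condition, and even for finite dimensionality of the eigenspaces of $L_0$. A finer question is whether $\chi_\cA(t)$ obeys Cardy's formula \cite{Cdy} as $t\to0$. The usual derivation of this formula needs modular invariance, which general nets do not have. We answer both questions here.

\subsection{Main results}

Cut the circle into four intervals, and let $E$ and $E'$ be the unions of the two pairs of non-adjacent ones. The \emph{$\mu$-index} of $\cA$ is the index $\mu_\cA=[\cA(E')':\cA(E)]\in[1,\infty]$. The net is \emph{completely rational} if it is split and strongly additive with $\mu_\cA<\infty$ \cite{KLM}. By \cite{LX,MTW}, the last condition implies the other two.

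\begin{theorem}\label{thm:main}
Let $\cA$ be a conformal net with central charge $c$.
\begin{itemize}
\item[(1)] The character $\chi_\cA(t)$ is finite for all $t>0$.
\item[(2)] The function
\[
F_\cA(t)=e^{-\pi c/12t}\prod_{n\geq1}\big(1+e^{-2\pi n/t}\big)^c\cdot\chi_\cA(t)
\]
is non-decreasing on $(0,\infty)$, and
\[
\lim_{t\to0}e^{-\pi c/12t}\chi_\cA(t)=\mu_\cA^{-1/2}.
\]
Thus $\cA$ is completely rational if and only if this limit is non-zero.
\item[(3)] For $n\geq c/24$, we have $\dim\ker(L_0-n)\leq F_\cA(1)\,e^{2\pi\sqrt{cn/6}}$.
\item[(4)] If $\cA$ is completely rational and $\cB\subseteq\cA$ is a conformal subnet containing the Virasoro subnet, then
\[
\lim_{t\to0}\chi_\cA(t)/\chi_\cB(t)=[\cA:\cB],
\]
whether this index is finite or infinite.
\end{itemize}
\end{theorem}

Our rigidity criterion is modeled on the approach that Creutzig, McRae and Yang take for the singlet vertex algebras \cite{CMY}, building on \cite{TW}. A module and its contragredient have an evaluation map before any coevaluation is known to exist. Nesting two evaluations gives a pairing of fusion products, and hence a four-point function. One re-expands this function in the other channel, and rigidity follows when the coefficient of the vacuum is non-zero. In \cite{CMY} the function satisfies a BPZ equation, and the coefficient is read from a hypergeometric connection formula.

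We prove an analogous criterion for conformal nets and use it in the opposite direction, to learn about the four-point function. No differential equation is available. Instead, the nested pairing is the inner product of Connes fusion, so it is positive in both channels. The result is the following general theorem, in which $d(\pi)\in[1,\infty]$ is the statistical dimension. Recall that $\pi$ is rigid exactly when $d(\pi)<\infty$.

\begin{theorem}\label{thm:general}
Let $\pi$ be an irreducible representation of a conformal net in which the lowest eigenvalue $h$ of $L_0$ has finite multiplicity. Let $m$ be a unit eigenvector for $h$, and set $m(a)=e^{-aL_{-1}}m$. Then:
\begin{itemize}
\item[(1)] For $0<a<1$, the fusion $\Psi(a)=m(a)\boxtimes\overline{m(a)}$ is a well-defined vector of $\pi\boxtimes\overline\pi$.
\item[(2)] The four-point function $(2a)^{4h}\|\Psi(a)\|^2$ is non-decreasing in $a$.
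\item[(3)] Its limit as $a\to0$ is $1/d(\pi)$.
\end{itemize}
\end{theorem}

We apply this to the twisted representation of the orbifold $(\cA\otimes\cA)^{\mathbb{Z}/2}$. Its lowest-weight space is the vacuum line of $\cA$, so the hypothesis holds without any assumption on $\cA$. Its dimension is $\mu_\cA^{1/2}$, and we prove that its four-point function is $F_\cA(t)$.

Theorem \ref{thm:main} concerns the vacuum character only, and we make no claim about characters of other representations. Diffeomorphism covariance is essential: an infinite tensor product of non-trivial nets is M\"obius covariant, and its $L_0$-eigenspaces can be infinite dimensional.

\subsection{Connections to operator algebras, vertex algebras, and physics}

Kawahigashi and Longo obtained the limit in Theorem \ref{thm:main}(2) for completely rational nets whose characters are assumed to converge and to transform under $SL(2,\mathbb{Z})$ by the categorical modular data \cite{KL2}. For nets that come from strongly rational unitary vertex operator algebras, these assumptions follow from the theorems of Zhu and Huang \cite{Zh,Hu} and the recent comparison theorem of \cite{OA}. Theorem \ref{thm:main} needs neither rationality nor a vertex algebra. It also makes unconditional the nuclearity properties that \cite{BDL} derives from the trace class condition.

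Finite dimensionality of weight spaces is an axiom for vertex operator algebras, so part (1) is needed for any correspondence between the two frameworks that includes all conformal nets; see \cite{CKLW,HT} for this program. In the other direction, part (3) bounds the growth of every strongly local unitary vertex operator algebra. Part (4) says that the Jones index agrees with the index defined through characters by Dong, Jiao and Xu \cite{DJX}. The algebraic side of the method of \cite{CMY} has recently been developed much further \cite{EP,Mc}. Those papers deduce rigidity from moderate growth of tensor powers, which we do not assume.

Physicists have long known that the four-point function of twist fields is a torus partition function \cite{DFMS,He}, and that four-point functions compute R\'enyi relative entropies \cite{La}. Several of our tools also have earlier sources. The twisted representation is due to Longo and Xu \cite{LX}. Propagating information from an arc of rotations by holomorphy is the main device of \cite{MTW}; we make it quantitative by interpolation, in the spirit of \cite{Ko1}. Lemma \ref{lem:weight} is a form of Longo's index formula \cite{Lo1}. Our point insertions are scaling limits as in \cite{FJ}, and a much more complete theory of such insertions appears in \cite{HT}.

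\subsection{Outline}

Section \ref{sec:background} collects the results on conformal nets that we use and describes the twisted representation. In Section \ref{sec:fusion}, we extend evaluation and fusion to lowest-weight vectors and prove the first two parts of Theorem \ref{thm:general}. The third part is proved in Section \ref{sec:rigidity}. In Section \ref{sec:characters}, we compute the four-point function of the twisted representation and deduce Theorem \ref{thm:main}.

\section{Conformal nets and their representations}\label{sec:background}

Hilbert spaces are separable, and inner products are linear in the second variable. An interval $J\subset S^1$ is open, connected, non-empty and non-dense, and $J'$ is the interior of its complement. We write $J\Subset I$ if $\overline J\subset I$. The right and left half circles are $I_+$ and $I_-$.

\subsection{Setting and definitions}

A \emph{conformal net} is an inclusion-preserving family of von Neumann algebras $\cA(J)$ on a Hilbert space $\cH$, together with a strongly continuous projective unitary representation $U$ of $\mathrm{Diff}_+(S^1)$, such that:
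\begin{itemize}
\item The algebras $\cA(J)$ and $\cA(J')$ commute.
\item The automorphism $\beta_\gamma=\mathrm{Ad}\,U(\gamma)$ maps $\cA(J)$ onto $\cA(\gamma J)$, and its restriction to $\cA(J)$ depends only on $\gamma|_J$.
\item The restriction of $U$ to the M\"obius group is a true representation, and rotations act by $e^{i\theta L_0}$ with $L_0\geq0$.
\item The kernel of $L_0$ is spanned by a unit vector $\Omega$ which is cyclic for the net.
\end{itemize}
We exclude the trivial case $\cH=\CC\Omega$. Each $\cA(J)$ is a type III factor with cyclic and separating vector $\Omega$. Moreover $\cA(J)'=\cA(J')$, and $\cA(I)=\bigcap_{J\Supset I}\cA(J)$ \cite{GF,GL}. If $J_1$ and $J_2$ have disjoint closures, then multiplication extends to an isomorphism of $\cA(J_1)\overline\otimes\cA(J_2)$ with $\cA(J_1)\vee\cA(J_2)$ \cite{MTW}.

Let $\cH_n=\ker(L_0-n)$, which for now may be infinite dimensional, and let $V$ be the algebraic direct sum of the $\cH_n$. We recall the following from \cite{GW,Car,FH,CKLW}. The space $V$ is a unitary Virasoro module of some central charge $c$, and $\cH$ is an orthogonal sum of completed irreducible Virasoro modules, each invariant under $U$. For a smooth complex vector field $X=\sum X_nz^{n+1}\partial_z$ on $S^1$, the operator $L(X)=\sum X_nL_n$ satisfies
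\begin{equation}\label{eqn:energy}
\|L(X)v\|\leq C\|X\|_{C^3}\|(1+L_0)v\|.
\end{equation}
If $X$ is tangent to $S^1$, then $U(\exp sX)=e^{sL(X)}$ up to a phase. Each $U(\gamma)$ preserves the smooth vectors for $L_0$, and there $U(\gamma)L(X)U(\gamma)^*-L(\gamma_*X)$ is a scalar given by the Schwarzian derivative. In particular, if $\gamma(e^{i\theta})=e^{if(\theta)}$ and $v\in\cH_n$ is a unit vector, then
\begin{equation}\label{eqn:schwarzian}
\la v,U(\gamma)L_0U(\gamma)^*v\ra=\int_0^{2\pi}\left(\Big(n-\frac c{24}\Big)(f')^2+\frac c{24}\Big(1+\Big(\frac{f''}{f'}\Big)^2\Big)\right)\frac{d\theta}{2\pi}.
\end{equation}

Let $\Delta$ and $\sJ$ be the modular operator and conjugation of $(\cA(I_+),\Omega)$. Those of $\cA(I_-)$ are $\Delta^{-1}$ and $\sJ$. By the Bisognano--Wichmann theorem \cite{GF,GL}, $\sJ$ implements the reflection $z\mapsto-\overline z$, and
\begin{equation}\label{eqn:BW}
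\Delta^{it}=U(\Lambda_t),\qquad\Lambda_t(z)=\frac{z\cosh\pi t-i\sinh\pi t}{iz\sinh\pi t+\cosh\pi t}.
\end{equation}
For $A\in\cA(I_+)$, set
\[
[A]=\Delta^{1/4}A\Omega.
\]
These vectors are dense in $\cH$, and they satisfy $\|[A]\|\leq\|A\|$ and $[A^*]=\sJ[A]$. Let $\kappa(z)=(1+z)/(1-z)$, and for $0<\epsilon\leq1$ let $\delta_\epsilon(z)=\kappa(\epsilon\kappa^{-1}(z))$. This is a M\"obius transformation of $S^1$ which contracts $I_+$ towards $1$. The operator identity of \cite[Section 3]{BDL} gives
\begin{equation}\label{eqn:BDL}
[\beta_{\delta_\epsilon}(A)]=\epsilon^{L_0}[A].
\end{equation}
Finally, put $\Theta=e^{i\pi L_0}$. Since $\Theta\Delta\Theta=\Delta^{-1}$, for $A,B\in\cA(I_+)$ we have
\begin{equation}\label{eqn:twopoint}
\la\Theta B\Omega,A\Omega\ra=\la\Theta[B],[A]\ra.
\end{equation}

\subsection{Representations and Connes fusion}

A \emph{representation} $\pi$ of $\cA$ on $\cK$ is a compatible family of normal unital representations of the $\cA(J)$. It carries a canonical action of the universal cover of the M\"obius group, which implements covariance and has $L_0\geq0$ \cite{DFK,We}. We write this action as $\xi\mapsto g\xi$. When $\pi$ is irreducible, it is the only action implementing covariance, and the spectrum of $L_0$ lies in $h+\mathbb{Z}_{\geq0}$ for a lowest eigenvalue $h$. The dimension of $\pi$ is defined by the minimal index:
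\[
d(\pi)^2=[\pi(\cA(I_+))':\pi(\cA(I_-))].
\]
If $\pi$ is irreducible and $d(\pi)<\infty$, this subfactor has trivial relative commutant \cite[Theorem 2.3]{GL}.

A vector $\xi\in\cK$ is \emph{bounded on $J$} if $\xi=\hat\xi\Omega$ for a bounded operator $\hat\xi:\cH\to\cK$ intertwining the actions of $\cA(J')$. These vectors form a dense subspace $\cK(J)$, and $\hat\xi^*\hat\eta\in\cA(J)$ for $\xi,\eta\in\cK(J)$. A M\"obius transformation $g$ maps $\cK(J)$ onto $\cK(gJ)$ and preserves $\|\hat\xi\|$.

The conjugate $\overline\pi$ acts on $\overline\cK$ by $\overline\pi(A)\overline\xi=\overline{\pi(\sJ A\sJ)\xi}$. Its M\"obius action is that of $\cK$ twisted by the reflection. Thus $e^{i\theta L_0}\overline\xi=\overline{e^{-i\theta L_0}\xi}$ and $\Lambda_t\overline\xi=\overline{\Lambda_t\xi}$.

The Connes fusion $\cL=\cK\boxtimes\overline\cK$ is the Hilbert space spanned by vectors $\xi\boxtimes\overline\eta$, for $\xi,\eta\in\cK(I_-)$, with
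\begin{equation}\label{eqn:fusion}
\la\xi_1\boxtimes\overline{\eta_1},\xi_2\boxtimes\overline{\eta_2}\ra=\la\Omega,\hat\xi_1^*\hat\xi_2\,\sJ\hat\eta_1^*\hat\eta_2\sJ\,\Omega\ra.
\end{equation}
It carries the representation $\pi\boxtimes\overline\pi$, whose M\"obius action has the following property \cite{Wa}, \cite[Section 2]{Gu}. If $J\Subset I_-$ and $\xi,\eta\in\cK(J)$, then
\begin{equation}\label{eqn:covariance}
g(\xi\boxtimes\overline\eta)=g\xi\boxtimes g\overline\eta
\end{equation}
for all $g$ in a neighborhood of the identity that depends only on $J$. From \eqref{eqn:fusion},
\begin{equation}\label{eqn:twobounds}
\|\xi\boxtimes\overline\eta\|\leq\min\big(\|\hat\xi\|\|\eta\|,\ \|\xi\|\|\hat\eta\|\big).
\end{equation}
Approximating one factor at a time, we see that the vectors $\xi\boxtimes\overline\eta$ with $\xi,\eta\in\cK(J)$ are total in $\cL$ for each $J\Subset I_-$.

\subsection{The twisted representation}

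Let $\cD$ be the subnet of $\cA\otimes\cA$ fixed by the flip. It is a conformal net on the symmetric part of $\cH\otimes\cH$, and its modular operator is the restriction of $\Delta\otimes\Delta$. For an interval $J$, let $\pm s$ be the two branches of the square root on $J$. By the split property, the formula
\[
\tau_J(A\otimes B)=\beta_s(A)\beta_{-s}(B)=\beta_s(A)\,\Theta\beta_s(B)\Theta
\]
defines a normal representation of $\cA(J)\overline\otimes\cA(J)$ on $\cH$. Exchanging the branches composes $\tau_J$ with the flip, and so does conjugation by $\Theta$. Hence the $\tau_J$ restrict to a representation $\tau$ of $\cD$ on $\cK_\tau=\ker(\Theta-1)$. The next result is essentially in \cite{LX}. We include a proof to show that it needs no finiteness assumption.

\begin{prop}\label{prop:twist}
The representation $\tau$ is irreducible, its lowest-weight space is $\CC\Omega$ with weight $h=c/16$, and $d(\tau)^2=\mu_\cA$.
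\end{prop}
\begin{proof}
If $\gamma$ is supported in an interval, then $\tau(U(\gamma)\otimes U(\gamma))$ agrees up to a phase with $U(\widetilde\gamma)$, where $\widetilde\gamma$ is a lift of $\gamma$ through $z\mapsto z^2$. Such $\gamma$ generate $\mathrm{Diff}_+(S^1)$. So the commutant of $\tau$ commutes with $L_0$ and preserves $\CC\Omega$. The vectors $\tau(A\otimes1+1\otimes A)\Omega=(1+\Theta)\beta_s(A)\Omega$ are dense in $\cK_\tau$, and therefore $\tau$ is irreducible. The lifts of M\"obius transformations are generated by $\frac12L_{\pm2}$ and $\frac12L_0+\frac c{16}$, which satisfy the $\mathfrak{sl}_2$ relations. This gives the lowest-weight space.

Let $E$ and $E'$ be the preimages of $I_-$ and $I_+$ under $z\mapsto z^2$, and set $P=\cA(E)$ and $Q=\cA(E')'$. We use a superscript $\Theta$ for fixed points under $\mathrm{Ad}\,\Theta$. The commutant of $\cA(E')^\Theta$ is generated by $Q$ and $\Theta$, so its compression to $\cK_\tau$ is the restriction of $Q^\Theta$. This restriction is faithful because $\Omega$ separates $Q$. Thus the subfactor defining $d(\tau)$ is $P^\Theta\subseteq Q^\Theta$. The involution $\mathrm{Ad}\,\Theta$ is non-trivial on $P$ and $Q$ and has factorial fixed points, so it is outer on both. Then $[P:P^\Theta]=[Q:Q^\Theta]=2$, and multiplicativity of the index gives $[Q^\Theta:P^\Theta]=[Q:P]$.
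\end{proof}

\section{Fusion of lowest-weight vectors}\label{sec:fusion}

In this section and the next, $\pi$ is a representation of an arbitrary conformal net $\cA$ on $\cK$, and $\pi$, $h$ and $m$ are as in Theorem \ref{thm:general}.

\subsection{Evaluation on half-bounded vectors}

For $\xi,\eta\in\cK(I_-)$, define the \emph{evaluation}
\[
e(\xi,\eta)=\Delta^{-1/4}\hat\xi^*\hat\eta\Omega\in\cH.
\]
It exists whether or not $\pi$ is rigid, and it is characterized by
\begin{equation}\label{eqn:eval}
\la e(\xi,\eta),[A]\ra=\la\eta,\pi(A)\xi\ra\qquad(A\in\cA(I_+)).
\end{equation}
Since $\sJ y\Omega=\Delta^{-1/2}y^*\Omega$ for $y\in\cA(I_-)$, the inner product \eqref{eqn:fusion} is a pairing of two evaluations:
\begin{equation}\label{eqn:nested}
\la\xi_1\boxtimes\overline{\eta_1},\xi_2\boxtimes\overline{\eta_2}\ra=\la e(\xi_2,\xi_1),e(\eta_2,\eta_1)\ra.
\end{equation}
This is the analogue of the nested pairing in \cite[Section 4.4]{CMY}. We do not know that $m$ is bounded on any interval, so we need a larger class of vectors.

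\begin{defn}
A vector $\xi\in\cK$ is \emph{half-bounded on $J$} if $\xi=\sum_n\xi_n$ with $\xi_n\in\cK(J)$ and $\sum_n\|\xi_n\|^{1/2}\|\hat\xi_n\|^{1/2}<\infty$. We write $|\xi|_J$ for the infimum of these sums.
\end{defn}

Note that $\|\xi\|\leq|\xi|_J$, that $|g\xi|_{gJ}=|\xi|_J$, and that $|\xi|_J$ does not increase when $J$ is enlarged.

\begin{lemma}\label{lem:extend}
Fusion and evaluation extend to vectors $\xi,\eta$ that are half-bounded on $I_-$. The extensions satisfy \eqref{eqn:eval} and \eqref{eqn:nested}, and
\[
\|\xi\boxtimes\overline\eta\|\leq|\xi|_{I_-}|\eta|_{I_-}.
\]
If $\xi$ and $\eta$ are half-bounded on some $J\Subset I_-$, then \eqref{eqn:covariance} also holds.
\end{lemma}
\begin{proof}
For bounded vectors, \eqref{eqn:twobounds} gives $\|\xi\boxtimes\overline\eta\|^2\leq\|\xi\|\|\hat\xi\|\|\eta\|\|\hat\eta\|$. The same bound holds for the evaluation, since
\[
\|e(\xi,\eta)\|^2\leq\|\hat\xi^*\hat\eta\Omega\|\,\|\Delta^{-1/2}\hat\xi^*\hat\eta\Omega\|=\|\hat\xi^*\eta\|\,\|\hat\eta^*\xi\|.
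\]
So $\sum_{n,l}\xi_n\boxtimes\overline{\eta_l}$ and $\sum_{n,l}e(\xi_n,\eta_l)$ converge absolutely, and all the identities pass to the sums. By \eqref{eqn:twobounds}, fusion with a fixed bounded vector is continuous for the Hilbert space norm. Summing over $n$ first, or over $l$ first, shows that the first sum does not depend on the decompositions. The second does not by \eqref{eqn:eval}.
\end{proof}

All the finiteness in this paper comes from the following estimate.

\begin{prop}\label{prop:half}
The vector $m$ is half-bounded on every interval $J$ longer than a half circle.
\end{prop}
\begin{proof}
Choose a short interval $J_0$ and an arc $\Gamma\subset S^1$ of normalized length $\rho>\frac12$ such that $zJ_0\subseteq J$ for all $z\in\Gamma$. The projection of $\cK(J_0)$ to the lowest-weight space is dense, hence surjective. So some $\xi\in\cK(J_0)$ projects to $m$. The function $f(z)=z^{L_0-h}\xi$ is holomorphic on the unit disc and continuous on its closure, with $f(0)=m$. On $S^1$ it has norm $\|\xi\|$. For $z\in\Gamma$, the vector $f(z)$ is a rotation of $\xi$ up to a phase, so it is bounded on $J$ with operator norm $\|\hat\xi\|$.

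Let $\phi$ be the holomorphic function on the disc with $\phi(0)=0$ whose real part is the Poisson integral of $1_\Gamma-\rho$. Then $e^{n\phi}$ is bounded, and its boundary modulus is $e^{n(1-\rho)}$ on $\Gamma$ and $e^{-n\rho}$ off $\Gamma$. The mean of $e^{n\phi}f$ over $S^1$ is $m$. Let $m_n$ be the contribution of $\Gamma$ to this mean. Integrating the corresponding intertwiners, we get $m_n\in\cK(J)$ with
\[
\|\hat m_n\|\leq e^{n(1-\rho)}\|\hat\xi\|,\qquad\|m-m_n\|\leq e^{-n\rho}\|\xi\|.
\]
In the decomposition $m=m_0+\sum_n(m_{n+1}-m_n)$, the $n$th term therefore contributes $O(e^{n(1/2-\rho)})$ to $|m|_J$. This is summable.
\end{proof}

\subsection{The four-point function}

For $|w|<1$, let $g_w(z)=(z-w)/(1-\overline wz)$, lifted along the path $g_{sw}$, $0\leq s\leq1$. Then
\[
m(w):=e^{-wL_{-1}}m=(1-|w|^2)^{-h}g_wm
\]
is holomorphic in $w$. If $\mathrm{Re}\,w>0$, then $g_w^{-1}I_-$ is longer than a half circle. By Proposition \ref{prop:half}, each such $w$ has a neighborhood on which $|m(\cdot)|_J$ is bounded for a single interval $J\Subset I_-$. So we may define
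\[
\Psi(w)=m(w)\boxtimes\overline{m(\overline w)}\qquad(|w|<1,\ \mathrm{Re}\,w>0).
\]
This proves Theorem \ref{thm:general}(1).

\begin{prop}\label{prop:scaling}
For $0<a<1$ and $0<s\leq1$, we have $s^{L_0}\Psi(a)=s^{2h}\Psi(sa)$.
\end{prop}
\begin{proof}
If $\eta$ is bounded on $I_-$, then $m(w)\boxtimes\overline\eta$ is holomorphic in $w$ by \eqref{eqn:twobounds}. The same holds for half-bounded $\eta$, by locally uniform convergence. Arguing likewise in the second factor, we find that $m(w)\boxtimes\overline{m(\overline{w'})}$ is separately holomorphic and locally bounded in $(w,w')$. Hence $\Psi$ is holomorphic.

Since $e^{i\theta L_0}m(w)=e^{ih\theta}m(e^{i\theta}w)$, equation \eqref{eqn:covariance} gives
\[
e^{i\theta L_0}\Psi(a)=e^{2ih\theta}\Psi(e^{i\theta}a)
\]
for $\theta$ in a small real interval around $0$. Because $L_0\geq0$ on $\cL$, both sides extend holomorphically to the half strip above this interval, continuously up to the interval. So they agree on the half strip, and we take $e^{i\theta}=s$.
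\end{proof}

It follows that $(2sa)^{4h}\|\Psi(sa)\|^2=(2a)^{4h}\|s^{L_0}\Psi(a)\|^2$. This proves Theorem \ref{thm:general}(2). It also shows that
\begin{equation}\label{eqn:limit}
\lim_{a'\to0}(2a')^{4h}\|\Psi(a')\|^2=(2a)^{4h}\|P_0\Psi(a)\|^2,
\end{equation}
where $P_0$ is the projection of $\cL$ onto $\cL_0=\ker L_0$.

\section{Rigidity}\label{sec:rigidity}

We now show that the vacuum coefficient \eqref{eqn:limit} is non-zero exactly when $\pi$ is rigid, and we compute it. There are three steps:
\begin{itemize}
\item[(1)] Express $d(\pi)$ as the total mass of a weight $\varphi$.
\item[(2)] Show that a non-zero vector in $\cL_0$ forces $\varphi$ to be finite.
\item[(3)] When $\varphi$ is finite, pair its vector representative with $\Psi(a)$.
\end{itemize}

\subsection{The dimension as the mass of a weight}

Set $M=\pi(\cA(I_-))$ and $N=\pi(\cA(I_+))$, so that $M\subseteq N'$. Let $\omega_-$ and $\omega_+$ be the vacuum states of $M$ and $N$. Let $D^{it}$ be the action of $\Lambda_{-t}$ on $\cK$. By \eqref{eqn:BW}, it implements the modular automorphisms $\sigma_t^{\omega_-}$ of $M$ and $\sigma_{-t}^{\omega_+}$ of $N$. By Connes' characterization of spatial derivatives \cite{Co}, there are unique faithful normal semifinite weights $\varphi$ on $N'$ and $\varphi'$ on $M'$ such that
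\[
d\varphi/d\omega_+=D,\qquad d\varphi'/d\omega_-=D^{-1}.
\]

\begin{lemma}\label{lem:weight}
We have $\varphi(1)=d(\pi)$, whether finite or infinite.
\end{lemma}
\begin{proof}
Rotation by a half turn exchanges $M$ with $N$ and $D$ with $D^{-1}$, so $\varphi(1)=\varphi'(1)$. The modular group of $\varphi$ restricts to that of $\omega_-$. By \cite{Ha}, this means $\varphi=\omega_-\circ P$ for an operator-valued weight $P$ from $N'$ to $M$. The dual operator-valued weight $P^{-1}$ from $M'$ to $N$ is defined by
\[
d(\omega_-\circ P)/d\omega_+=d\omega_-/d(\omega_+\circ P^{-1}),
\]
so $\varphi'=\omega_+\circ P^{-1}$. If $\varphi(1)<\infty$, then $P/\varphi(1)$ is a conditional expectation, and its index in the sense of \cite{Ko2} is $\varphi(1)P^{-1}(1)=\varphi(1)^2$. In particular $d(\pi)<\infty$.

Conversely, suppose $d(\pi)<\infty$. Then $M'\cap N'=\CC$, so all faithful normal semifinite operator-valued weights from $N'$ to $M$ are proportional \cite{Ha}. Thus $P$ is a multiple of the minimal expectation. So $\varphi(1)<\infty$, and $\varphi(1)^2=d(\pi)^2$.
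\end{proof}

\subsection{The vacuum channel}

The algebra $N'$ acts on $\cL$ by $x(\xi\boxtimes\overline\eta)=x\xi\boxtimes\overline\eta$, and this action is a standard form. Indeed, since $\cA(I_+)$ is of type III, we may identify $\cK$ with $\cH$ as an $\cA(I_+)$-module. Then $N'=\cA(I_-)$ and $\cK(I_-)=N'\Omega$, and by \eqref{eqn:fusion},
\begin{equation}\label{eqn:standard}
x\Omega\boxtimes\overline{y\Omega}\longmapsto x\sJ y\Omega
\end{equation}
is a unitary from $\cL$ to $\cH$. The natural cone is the closure of the set of vectors $\xi\boxtimes\overline\xi$.

By \eqref{eqn:covariance} and density, $\Lambda_{-t}$ acts on $\cL$ by $\xi\boxtimes\overline\eta\mapsto D^{it}\xi\boxtimes\overline{D^{it}\eta}$. This preserves the cone, so it is the canonical implementation of $\sigma_t^\varphi$. In a positive-energy representation, the vectors fixed by rotations and the vectors fixed by dilations are both exactly the M\"obius-invariant vectors; the second assertion is Mautner's lemma. Thus $\cL_0$ is the fixed space of this canonical implementation.

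\begin{lemma}\label{lem:separating}
Every non-zero $\zeta\in\cL_0$ is separating for $N'$.
\end{lemma}
\begin{proof}
Consider the two one-parameter parabolic semigroups which fix an endpoint of $I_-$ and map $I_-$ into itself. If $g$ belongs to one of them, then $gN'g^{-1}\subseteq N'$ on $\cK$. We claim that conjugation by $g$ is compatible with the action of $N'$ on $\cL$.

Suppose first that $x\in\pi(\cA(J'))'$ with $J\Subset I_-$. Then $x$ preserves $\cK(J)$, so the claim for $x$ follows from \eqref{eqn:covariance} when $g$ is small. It follows for all $g$ in the semigroup by subdividing the path from the identity to $g$. These $x$ generate $N'$, because $\bigcap_{J\Subset I_-}\cA(J')=\cA(I_+)$. Normality now proves the claim.

Let $p\in N'$ be the largest projection with $p\zeta=0$. Since $g\zeta=\zeta$, the projection $gpg^{-1}$ also annihilates $\zeta$. So $p\cK$ is invariant under both semigroups. Their generators are semibounded, so by analytic continuation $p\cK$ is invariant under the two full parabolic groups. These generate the M\"obius action. Then $p$ commutes with every M\"obius translate of $N$, and irreducibility of $\pi$ gives $p=0$.
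\end{proof}

\begin{prop}\label{prop:vacuum}
For $0<a<1$, we have $(2a)^{4h}\|P_0\Psi(a)\|^2=1/d(\pi)$.
\end{prop}
\begin{proof}
Suppose $\cL_0$ contains a non-zero vector $\zeta$. If $p$ is a non-zero projection in the centralizer of $\varphi$, then $p\zeta$ is a non-zero vector of $\cL_0$ annihilated by $1-p$. So $p=1$ by Lemma \ref{lem:separating}, and the centralizer is trivial. The vector functional of $\zeta$ is normal and invariant under $\sigma^\varphi$. By \cite{PT}, it has a density with respect to $\varphi$ that is affiliated with the centralizer, so it is a multiple of $\varphi$. Hence $d(\pi)=\varphi(1)<\infty$. This proves the proposition when $d(\pi)=\infty$.

Now let $d(\pi)<\infty$, and let $\Omega_\varphi$ represent $\varphi$ in the natural cone. Then $\Omega_\varphi\in\cL_0$ and $\|\Omega_\varphi\|^2=d(\pi)$. The fixed space of the modular group is the closure of the centralizer applied to $\Omega_\varphi$, so $\cL_0=\CC\Omega_\varphi$. In the model \eqref{eqn:standard}, $D$ is the relative modular operator, and $D^{1/2}y\Omega=\sJ y^*\Omega_\varphi$ for $y\in N'$. Therefore
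\begin{equation}\label{eqn:coev}
\la\Omega_\varphi,\xi\boxtimes\overline\eta\ra=\la D^{1/4}\eta,D^{1/4}\xi\ra
\end{equation}
for $\xi,\eta\in\cK(I_-)$. In particular $\|D^{1/4}\xi\|^2\leq d(\pi)^{1/2}\|\xi\|\|\hat\xi\|$. Since $D^{1/4}$ is closed, half-bounded vectors lie in its domain and satisfy \eqref{eqn:coev}.

A M\"obius transformation with matrix $\left(\begin{smallmatrix}u&v\\ \overline v&\overline u\end{smallmatrix}\right)\in SU(1,1)$ has matrix coefficient $\overline u^{\,-2h}$ at $m$. Applying this to $g_a^{-1}\Lambda_{-t}g_a$ gives
\[
\la m(a),D^{it}m(a)\ra=\big((1-a^2)\cosh\pi t+2ia\sinh\pi t\big)^{-2h}.
\]
Continuing to $t=-i/2$, we get $\la\Omega_\varphi,\Psi(a)\ra=\|D^{1/4}m(a)\|^2=(2a)^{-2h}$. The result follows.
\end{proof}

Together with \eqref{eqn:limit}, this completes the proof of Theorem \ref{thm:general}.

\section{The vacuum character}\label{sec:characters}

It remains to compute the four-point function of $\tau$. By \eqref{eqn:nested}, it is the squared norm of an evaluation in $\cH\otimes\cH$, which we regard as a Hilbert--Schmidt operator. We first express this operator through the Virasoro algebra and then calculate its norm.

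\subsection{Point insertions}

The group of invertible formal series $\psi\in z\CC[[z]]$ acts on $V$ by operators $R_\psi$, with $R_{\exp X}=e^{L(X)}$ for $X\in z\CC[[z]]\partial_z$. They are bounded on each $V_{\leq n}=\bigoplus_{l\leq n}\cH_l$. For a formal Laurent vector field $X$,
\begin{equation}\label{eqn:coordinate}
R_\psi L(\psi^*X)=(L(X)+\ell_\psi(X))R_\psi,
\end{equation}
where the scalar $\ell_\psi(X)$ is a fixed multiple of the residue of $\psi^*X$ against the Schwarzian derivative of $\psi$ \cite[Section 8.2]{FB}.

The map $\kappa(z)=1+2z/(1-z)$ is represented by
\[
G=e^{L_{-1}}2^{L_0}e^{L_1}:V\longrightarrow\textstyle\prod_n\cH_n.
\]
The compression of $G$ to $V_{\leq n}$ is a product of invertible triangular operators, so it has a bounded inverse. If $Y\in\CC[z]\partial_z$ vanishes at $1$, then $L(Y)G=GL(\kappa^*Y)$. We write $[A]_n$ for the component of $[A]$ in $\cH_n$.

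\begin{lemma}\label{lem:expansion}
Let $A\in\cA(\delta_\epsilon I_+)$ with $\epsilon<\frac12$, and let $u\in\cH_l$. Then $\|[A]_n\|\leq\epsilon^n\|A\|$, and
\[
\la u,A\Omega\ra=\sum_n\la u,G[A]_n\ra,\qquad|\la u,G[A]_n\ra|\leq4^l(2\epsilon)^n\|u\|\|A\|.
\]
\end{lemma}
\begin{proof}
The first bound follows from \eqref{eqn:BDL}. By the Gauss decomposition of $\Lambda_t$, the matrix coefficients of $\Delta^{it}$ on $V$ are holomorphic for $|\mathrm{Im}\,t|<\frac12$. So for $0\leq s<\frac14$, the space $V$ lies in the domain of $\Delta^{-s}$, and
\[
\la\Delta^{-s}u,v\ra=\la e^{\tan(\pi s)L_1}u,(\cos\pi s)^{-2L_0}e^{\tan(\pi s)L_1}v\ra\qquad(v\in\cH_n).
\]
The operator $L_1$ has norm at most $n$ on $\cH_n$, so $\|e^{\tan(\pi s)L_1}v\|\leq2^n\|v\|$. The right side is therefore at most $4^l2^n\|u\|\|v\|$ in absolute value, and it tends to $\la u,Gv\ra$ as $s\to\frac14$. Since $\Delta^{-s}[A]\to A\Omega$, dominated convergence finishes the proof.
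\end{proof}

Fix $n$ and $A\in\cA(I_+)$, and set
\[
A_\epsilon=\epsilon^{-n}\beta_{\delta_\epsilon}\bigg(\prod_{l=0}^{n-1}\frac{\beta_{\delta_{1/2}}-2^{-l}}{2^{-n}-2^{-l}}\bigg)(A).
\]
Then $A_\epsilon\in\cA(\delta_\epsilon I_+)$ and $\|A_\epsilon\|=O(\epsilon^{-n})$. By \eqref{eqn:BDL}, $[A_\epsilon]$ converges to $v=[A]_n$ as $\epsilon\to0$. The vectors $v$ obtained in this way are dense in $\cH_n$.

\begin{prop}\label{prop:point}
Let $X$ be a smooth vector field tangent to $S^1$ and vanishing at $1$. Let $\psi$ be the Taylor series of $\kappa^{-1}\circ\exp X\circ\kappa$ at $0$. Then $[\beta_{\exp X}(A_\epsilon)]\to R_\psi v$ as $\epsilon\to0$.
\end{prop}
\begin{proof}
For $0\leq s\leq1$, the operator $A_{\epsilon,s}=\beta_{\exp sX}(A_\epsilon)$ has norm $O(\epsilon^{-n})$ and belongs to $\cA(\delta_{C\epsilon}I_+)$ for a constant $C$. Let $w_\epsilon(s)$ be the projection of $[A_{\epsilon,s}]$ to $V_{\leq n}$. By Lemma \ref{lem:expansion}, uniformly in $s$,
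\begin{equation}\label{eqn:truncate}
[A_{\epsilon,s}]=w_\epsilon(s)+O(\epsilon),\qquad A_{\epsilon,s}\Omega=Gw_\epsilon(s)+O(\epsilon).
\end{equation}
The second estimate holds in norm in each fixed degree.

For $u\in\cH_l$ and a smooth complex vector field $Z$, put
\[
d_Z=\la L(Z)^*u,A_{\epsilon,s}\Omega\ra-\la u,A_{\epsilon,s}L(Z)\Omega\ra.
\]
This is linear in $Z$, and $d_X=\partial_s\la u,A_{\epsilon,s}\Omega\ra$. By locality, $d_Z=0$ when $Z$ vanishes on $\delta_{C\epsilon}I_+$. By \eqref{eqn:energy}, $|d_Z|\leq C_l\epsilon^{-n}\|Z\|_{C^3}\|u\|$.

Write $X=Y+Z$, where $Y\in\CC[z]\partial_z$ and $Z$ vanishes to order $n+4$ at $1$. Cutting $Z$ off outside an arc of length $O(\epsilon)$ leaves $d_Z$ unchanged and makes $\|Z\|_{C^3}=O(\epsilon^{n+1})$. So $d_Z=O(\epsilon)\|u\|$. Since $L(Y)\Omega=0$, we obtain
\[
\partial_s\la u,A_{\epsilon,s}\Omega\ra=\la L(Y)^*u,A_{\epsilon,s}\Omega\ra+O(\epsilon)\|u\|.
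\]
Integrate in $s$, insert \eqref{eqn:truncate}, and use $L(Y)G=GL(\kappa^*Y)$. Inverting the compression of $G$ to $V_{\leq n}$ then gives
\[
w_\epsilon(s)=w_\epsilon(0)+\int_0^sL(\kappa^*Y)w_\epsilon(s')\,ds'+O(\epsilon).
\]
By Gronwall's inequality, $w_\epsilon(1)\to e^{L(\kappa^*Y)}v$. This limit is $R_\psi v$, because the Taylor series of $\kappa^*Z$ acts as zero on $V_{\leq n}$.
\end{proof}

We now apply Section \ref{sec:fusion} to the representation $\tau$ of $\cD$, with $m=\Omega$ and $h=c/16$. Given $0<a<1$, set
\[
b=\frac{1-a}{1+a},\qquad\psi_b(z)=\frac{bz}{1+\sqrt{1-b^2z^2}}.
\]
Then $g_a^{-1}=\delta_b$. If $s$ is the principal square root, then $\kappa^{-1}\circ s\circ\delta_b\circ\kappa=\psi_b$.

\begin{prop}\label{prop:HS}
There is a Hilbert--Schmidt operator $T_b$ on $\cH$ such that
\begin{equation}\label{eqn:Tb}
\la v',T_bv\ra=\la\Theta R_{\psi_b}v',R_{\psi_b}v\ra\qquad(v,v'\in V),
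\end{equation}
and $\|T_b\|_\HS^2=(1-a^2)^{c/4}\|\Psi(a)\|^2$.
\end{prop}
\begin{proof}
The vector $\xi=g_am=(1-a^2)^hm(a)$ is half-bounded on $I_-$. Its evaluation $e=e(\xi,\xi)$ is a symmetric vector of $\cH\otimes\cH$, and $\|e\|=(1-a^2)^{2h}\|\Psi(a)\|$ by \eqref{eqn:nested}. Define $T_b$ by $\la v',T_bv\ra=\la e,v\otimes\sJ v'\ra$, so that $\|T_b\|_\HS=\|e\|$.

By \eqref{eqn:eval} and covariance, $\la e,[x]\ra=\la\Omega,\tau_{I_+}(\beta_{\delta_b}(x))\Omega\ra$ for $x\in\cD(I_+)$. Both sides are invariant under the flip, so this holds for all $x\in\cA(I_+)\overline\otimes\cA(I_+)$. Taking $x=A\otimes B^*$ and using \eqref{eqn:twopoint}, we find
\[
\la[B],T_b[A]\ra=\la\Theta[\beta_{s\circ\delta_b}(B)],[\beta_{s\circ\delta_b}(A)]\ra.
\]
Replace $A$ and $B$ by families $A_\epsilon$ and $B_\epsilon$ as above. We have $\beta_{\delta_b}(A_\epsilon)=b^nA_{b\epsilon}$, and near $1$ the map $s$ is the time-one flow of $-(\log2)\,\theta\partial_\theta$. So Proposition \ref{prop:point} gives \eqref{eqn:Tb} on a dense subspace of each $\cH_{n'}\times\cH_n$. Both sides are continuous there.
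\end{proof}

\subsection{The Hilbert--Schmidt norm}

By \eqref{eqn:Tb}, $T_b$ is block diagonal for any orthogonal decomposition of $\cH$ into completed irreducible Virasoro modules. Let $K$ and $K'$ be the complete elliptic integrals of modulus $k=b^2$ and of the complementary modulus, and let $q=e^{-\pi K'/K}$. We use the classical formulas \cite{WW}
\begin{equation}\label{eqn:elliptic}
\int_0^{2\pi}\frac{d\theta}{|1-ke^{2i\theta}|}=4K,\qquad k\frac{d\log q}{dk}=\frac{\pi^2}{2(1-k^2)K^2},\qquad\lim_{k\to0}\frac q{k^2}=\frac1{16}.
\end{equation}

\begin{prop}\label{prop:norm}
Let $W\subseteq V$ be an irreducible Virasoro submodule, and let $N_W(b)$ be the squared Hilbert--Schmidt norm of $T_b$ on its completion. Then
\[
N_W(b)=\left(\frac{b^2}{4(1-b^4)}\right)^{c/12}\Tr_Wq^{L_0-c/24}.
\]
\end{prop}
\begin{proof}
We work on the completion of $W$. Put $\psi=\psi_b$ and $\widetilde\psi(z)=-1/\psi(1/z)$. The curves $\psi(S^1)$ and $\widetilde\psi(S^1)$ bound a closed annulus $\Sigma$ separating $0$ from $\infty$. The map $y\mapsto z=2y/(b(1+y^2))$ inverts $\psi$, and it makes $\Sigma$ a double cover of $\{|z|\geq1\}\cup\{\infty\}$ branched at $\pm1/b$.

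We first show that $T_b$ is the operator associated with this annulus. Let $X$ be a Laurent polynomial vector field. Apply \eqref{eqn:coordinate} on both sides of the inner product in \eqref{eqn:Tb}, using $\Theta R_\psi=R_{-\psi}$ and $L_n^*=L_{-n}$. This gives
\begin{equation}\label{eqn:ward}
\la v',T_bL(\psi^*X)v\ra=\la L(\widetilde\psi^*X)^*v',T_bv\ra+\ell(X)\la v',T_bv\ra,
\end{equation}
where the scalar $\ell(X)$ is a contour integral over $\partial\Sigma$ that is linear in $X$. Since $T_b$ is bounded, Runge's theorem and \eqref{eqn:energy} extend \eqref{eqn:ward} to all $X$ holomorphic near $\Sigma$ and all smooth vectors $v,v'$.

Let $\zeta$ map $\Sigma$ conformally onto $\{r\leq|\zeta|\leq1\}$, with $\psi(S^1)$ going to the inner circle. It extends holomorphically across $\partial\Sigma$. The maps $\gamma=r^{-1}\zeta\circ\psi$ and $\widetilde\gamma=\zeta\circ\widetilde\psi$ belong to $\mathrm{Diff}_+(S^1)$. Taking $X=\zeta^{n+1}\partial_\zeta$ in \eqref{eqn:ward}, we see that $S=U(\widetilde\gamma)T_bU(\gamma)^*$ satisfies
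\[
r^nSL_n=(L_n+\ell_n)S
\]
in matrix coefficients, for some scalars $\ell_n$. The case $n=0$ shows that $S$ preserves $W$. Also $S\neq0$, by \eqref{eqn:Tb} applied to the lowest-weight vector. The Virasoro relations then force $\ell_n=0$ for all $n$, and Schur's lemma shows that $S$ is a multiple of $r^{L_0}$. Hence
\begin{equation}\label{eqn:TT}
T_b^*T_b=C(b)\,U(\gamma)^*r^{2L_0}U(\gamma),\qquad C(b)>0.
\end{equation}

Next we determine $r$ and $\gamma$. The differential $\nu=dz/\sqrt{(z^2-b^2)(1-b^2z^2)}$ is holomorphic on $\Sigma$. On both boundary circles it equals $\pm i\,d\theta/|1-ke^{2i\theta}|$. So $\mathrm{Re}\int\nu$ is harmonic and constant on each boundary circle, which means that $\nu$ is a real multiple of $d\log\zeta$. Its period has modulus $4K$, and its integral across $\Sigma$ has modulus
\[
2\int_1^{1/b}\nu=\int_b^{1/b}\nu=K'.
\]
Writing $\gamma(e^{i\theta})=e^{if(\theta)}$, we conclude that
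\[
r^2=q,\qquad f'(\theta)=\frac{\pi}{2K\,|1-ke^{2i\theta}|}.
\]
Expanding in Fourier series and using \eqref{eqn:elliptic},
\begin{equation}\label{eqn:means}
\int_0^{2\pi}(f')^2\frac{d\theta}{2\pi}=\frac{\pi^2}{4(1-k^2)K^2}=\frac b4\frac{d\log q}{db},\qquad\int_0^{2\pi}\Big(\frac{f''}{f'}\Big)^2\frac{d\theta}{2\pi}=\frac{2k^2}{1-k^2}.
\end{equation}

Finally we find the normalization. Since $R_{\psi_b}=R_{\psi_1}b^{L_0}$, the block of $T_b$ between degrees $n$ and $n'$ is $b^{n+n'}$ times a fixed matrix. As $T_b$ is self-adjoint, it follows that $bN_W'(b)=4\Tr(T_bL_0T_b^*)$. By \eqref{eqn:TT}, \eqref{eqn:schwarzian} and \eqref{eqn:means},
\begin{align*}
b\frac{d}{db}\log N_W(b)&=\frac{4\Tr_W\big(q^{L_0}U(\gamma)L_0U(\gamma)^*\big)}{\Tr_Wq^{L_0}}\\
&=b\frac d{db}\log\Tr_Wq^{L_0-c/24}+\frac c6\cdot\frac{1+b^4}{1-b^4}.
\end{align*}
So the two sides of the proposition are proportional. If $n$ is the lowest weight of $W$, then both are asymptotic to $(b/2)^{4n}$ as $b\to0$, by \eqref{eqn:Tb} and \eqref{eqn:elliptic}. Hence they are equal.
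\end{proof}

\subsection{Proof of the main theorem}

Define $t>0$ by $q=e^{-2\pi t}$. Then $a\mapsto t$ is an increasing bijection from $(0,1)$ to $(0,\infty)$. Sum Proposition \ref{prop:norm} over an orthogonal decomposition of $\cH$ into irreducible Virasoro modules:
\[
\left(\frac{b^2}{4(1-b^4)}\right)^{c/12}\chi_\cA(t)=\|T_b\|_\HS^2.
\]
The right side is finite by Proposition \ref{prop:HS}. This proves Theorem \ref{thm:main}(1).

Since $2a/(1-a^2)=(1-b^2)/2b$, the same proposition gives
\[
(2a)^{c/4}\|\Psi(a)\|^2=\left(\frac{(1-k)^4}{1024\,k(1+k)^2}\right)^{c/24}\chi_\cA(t).
\]
Let $\lambda$ be the modular lambda function, so that $k^2=\lambda(2it)$. By Landen's transformation, $\lambda(i/t)=(1-k)^2/(1+k)^2$. Jacobi's product formulas \cite{WW} then give
\[
\frac{(1-k)^4}{1024\,k(1+k)^2}=\frac{\lambda(i/t)^2}{256\,(1-\lambda(i/t))}=e^{-2\pi/t}\prod_{n\geq1}\big(1+e^{-2\pi n/t}\big)^{24}.
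\]
Therefore $F_\cA(t)=(2a)^{4h}\|\Psi(a)\|^2$ with $h=c/16$. Part (2) now follows from Theorem \ref{thm:general} and Proposition \ref{prop:twist}.

For $t\leq1$, part (2) gives
\[
\dim\cH_n\leq e^{2\pi tn}\chi_\cA(t)\leq F_\cA(1)\,e^{2\pi tn+\pi c/12t}.
\]
Taking $t=\sqrt{c/24n}$ proves part (3).

In part (4), the two nets have the same central charge, so part (2) shows that $\chi_\cA/\chi_\cB$ tends to $(\mu_\cB/\mu_\cA)^{1/2}$. If $[\cA:\cB]<\infty$, then $\cB$ is completely rational \cite{Lo2} and $\mu_\cB=[\cA:\cB]^2\mu_\cA$ \cite{KLM}, as required. Suppose instead that $[\cA:\cB]=\infty$. The inclusion is irreducible because $\cB$ contains the Virasoro subnet \cite{Car}. An irreducible local extension of a completely rational net has finite index \cite[Proposition 2.3]{KL1}. So $\mu_\cB=\infty$, and the limit is infinite. \qed

\begin{thebibliography}{DFMS}
\small

\bibitem[BDL]{BDL} D. Buchholz, C. D'Antoni and R. Longo, Nuclearity and thermal states in conformal field theory, \emph{Comm. Math. Phys.} \textbf{270} (2007).

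\bibitem[Cdy]{Cdy} J. Cardy, Operator content of two-dimensional conformally invariant theories, \emph{Nuclear Phys. B} \textbf{270} (1986).

\bibitem[Car]{Car} S. Carpi, On the representation theory of Virasoro nets, \emph{Comm. Math. Phys.} \textbf{244} (2004).

\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras to conformal nets and back, \emph{Mem. Amer. Math. Soc.} \textbf{254} (2018).

\bibitem[Co]{Co} A. Connes, On the spatial theory of von Neumann algebras, \emph{J. Funct. Anal.} \textbf{35} (1980).

\bibitem[CMY]{CMY} T. Creutzig, R. McRae and J. Yang, On ribbon categories for singlet vertex algebras, \emph{Comm. Math. Phys.} \textbf{387} (2021).

\bibitem[DFK]{DFK} C. D'Antoni, K. Fredenhagen and S. K\"oster, Implementation of conformal covariance by diffeomorphism symmetry, \emph{Lett. Math. Phys.} \textbf{67} (2004).

\bibitem[DFMS]{DFMS} L. Dixon, D. Friedan, E. Martinec and S. Shenker, The conformal field theory of orbifolds, \emph{Nuclear Phys. B} \textbf{282} (1987).

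\bibitem[DJX]{DJX} C. Dong, X. Jiao and F. Xu, Quantum dimensions and quantum Galois theory, \emph{Trans. Amer. Math. Soc.} \textbf{365} (2013).

\bibitem[EP]{EP} P. Etingof and D. Penneys, Rigidity of non-negligible objects of moderate growth in braided categories, arXiv:2412.17681.

\bibitem[FH]{FH} C. Fewster and S. Hollands, Quantum energy inequalities in two-dimensional conformal field theory, \emph{Rev. Math. Phys.} \textbf{17} (2005).

\bibitem[FJ]{FJ} K. Fredenhagen and M. J\"or\ss, Conformal Haag--Kastler nets, pointlike localized fields and the existence of operator product expansions, \emph{Comm. Math. Phys.} \textbf{176} (1996).

\bibitem[FB]{FB} E. Frenkel and D. Ben-Zvi, \emph{Vertex Algebras and Algebraic Curves}, second edition, Amer. Math. Soc., 2004.

\bibitem[GF]{GF} F. Gabbiani and J. Fr\"ohlich, Operator algebras and conformal field theory, \emph{Comm. Math. Phys.} \textbf{155} (1993).

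\bibitem[GW]{GW} R. Goodman and N. Wallach, Projective unitary positive-energy representations of $\mathrm{Diff}(S^1)$, \emph{J. Funct. Anal.} \textbf{63} (1985).

\bibitem[Gu]{Gu} B. Gui, Categorical extensions of conformal nets, \emph{Comm. Math. Phys.} \textbf{383} (2021).

\bibitem[GL]{GL} D. Guido and R. Longo, The conformal spin and statistics theorem, \emph{Comm. Math. Phys.} \textbf{181} (1996).

\bibitem[Ha]{Ha} U. Haagerup, Operator valued weights in von Neumann algebras I, II, \emph{J. Funct. Anal.} \textbf{32}, \textbf{33} (1979).

\bibitem[He]{He} M. Headrick, Entanglement R\'enyi entropies in holographic theories, \emph{Phys. Rev. D} \textbf{82} (2010).

\bibitem[HT]{HT} A. Henriques and J. Tener, Every conformal net has an associated unitary VOA, preprint (2025).

\bibitem[Hu]{Hu} Y.-Z. Huang, Rigidity and modularity of vertex tensor categories, \emph{Commun. Contemp. Math.} \textbf{10} (2008).

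\bibitem[KL1]{KL1} Y. Kawahigashi and R. Longo, Classification of local conformal nets. Case $c<1$, \emph{Ann. of Math.} \textbf{160} (2004).

\bibitem[KL2]{KL2} Y. Kawahigashi and R. Longo, Noncommutative spectral invariants and black hole entropy, \emph{Comm. Math. Phys.} \textbf{257} (2005).

\bibitem[KLM]{KLM} Y. Kawahigashi, R. Longo and M. M\"uger, Multi-interval subfactors and modularity of representations in conformal field theory, \emph{Comm. Math. Phys.} \textbf{219} (2001).

\bibitem[Ko1]{Ko1} H. Kosaki, Applications of the complex interpolation method to a von Neumann algebra: non-commutative $L^p$-spaces, \emph{J. Funct. Anal.} \textbf{56} (1984).

\bibitem[Ko2]{Ko2} H. Kosaki, Extension of Jones' theory on index to arbitrary factors, \emph{J. Funct. Anal.} \textbf{66} (1986).

\bibitem[La]{La} N. Lashkari, Relative entropies in conformal field theory, \emph{Phys. Rev. Lett.} \textbf{113} (2014).

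\bibitem[Lo1]{Lo1} R. Longo, An analogue of the Kac--Wakimoto formula and black hole conditional entropy, \emph{Comm. Math. Phys.} \textbf{186} (1997).

\bibitem[Lo2]{Lo2} R. Longo, Conformal subnets and intermediate subfactors, \emph{Comm. Math. Phys.} \textbf{237} (2003).

\bibitem[LX]{LX} R. Longo and F. Xu, Topological sectors and a dichotomy in conformal field theory, \emph{Comm. Math. Phys.} \textbf{251} (2004).

\bibitem[Mc]{Mc} R. McRae, Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras, arXiv:2611.17732.

\bibitem[MTW]{MTW} V. Morinelli, Y. Tanimoto and M. Weiner, Conformal covariance and the split property, \emph{Comm. Math. Phys.} \textbf{357} (2018).

\bibitem[OA]{OA} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[PT]{PT} G. Pedersen and M. Takesaki, The Radon--Nikodym theorem for von Neumann algebras, \emph{Acta Math.} \textbf{130} (1973).

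\bibitem[TW]{TW} A. Tsuchiya and S. Wood, The tensor structure on the representation category of the $\mathcal{W}_p$ triplet algebra, \emph{J. Phys. A} \textbf{46} (2013).

\bibitem[Wa]{Wa} A. Wassermann, Operator algebras and conformal field theory III, \emph{Invent. Math.} \textbf{133} (1998).

\bibitem[We]{We} M. Weiner, Conformal covariance and positivity of energy in charged sectors, \emph{Comm. Math. Phys.} \textbf{265} (2006).

\bibitem[WW]{WW} E. Whittaker and G. Watson, \emph{A Course of Modern Analysis}, fourth edition, Cambridge Univ. Press, 1927.

\bibitem[Zh]{Zh} Y. Zhu, Modular invariance of characters of vertex operator algebras, \emph{J. Amer. Math. Soc.} \textbf{9} (1996).

\end{thebibliography}

\end{document}
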